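\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmintro}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Sh}{\mathfrak{Sh}}
\newcommand{\Fuk}{\mathfrak{F}}
\newcommand{\fr}{\mathrm{fr}}
\DeclareMathOperator{\ms}{ss}
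\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cc}{cc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\title[Characteristic cycles and the Gauss map]{$K$-theoretic characteristic cycles and the Gauss map of Lagrangians in Weinstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Weinstein manifold which retracts onto a closed exact Lagrangian $M$, compatibly with tangent bundles. We show that the stable Gauss map of any closed exact Lagrangian isomorphic to $M$ in the microlocal Fukaya category of $X$ vanishes on homotopy groups, has finite odd order, and is null-homotopic if the Kummer--Vandiver conjecture holds. In an arbitrary stably polarized Weinstein manifold, the cycles dual to higher Maslov classes depend only on the class of the Lagrangian in the Grothendieck group. In cotangent bundles, the vanishing on homotopy groups extends to unobstructed immersions. The main tool is a characteristic cycle for microsheaves with coefficients in the algebraic $K$-theory of the integers. We compute it from the image of $J$ at the prime $2$, and from cyclotomic units at odd primes.
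\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Gauss map beyond cotangent bundles}

A closed exact Lagrangian $L$ in the cotangent bundle of a closed manifold $M$ projects to $M$ by a homotopy equivalence \cite{Ab,Kr}, although according to the recent preprint \cite{OAI} it need not be Hamiltonian isotopic to the zero-section. Abouzaid, Courte, Guillermou and Kragh \cite{ACGK} proved that its stable Gauss map $L\to U/O$ vanishes on all homotopy groups. Further constraints appear in \cite{Jin,AACK}, while the triviality of the map itself is kept as a hypothesis in \cite{AIS}. The proof in \cite{ACGK} uses generating functions, and hence the cotangent fibration. We show here that what constrains the Gauss map is the object defined by $L$ in the Fukaya category over $\Z$, so that the fibration can be dispensed with.

A \emph{stable polarization} of a Weinstein manifold $X^{2n}$ is a virtual real bundle $V$ of rank $n$ with a stable isomorphism $TX\simeq V\otimes\C$. Comparing $TL$ with $V$ gives the \emph{stable Gauss map} $g_L$ of a Lagrangian $L$, an element of the abelian group $[L,U/O]$. Nadler and Shende \cite{NS} associate to $X$ a category $\Sh(X)$ of microsheaves, here with coefficients in $\Z$, which is a model for the ind-completed wrapped Fukaya category \cite{GPS}. A \emph{brane}, that is, a closed connected exact Lagrangian $L$ with grading and orientation data, gives an object $\psi(L)$ whose endomorphisms compute $H^*(L;\Z)$. We write $\Fuk(X)$ for the stable subcategory generated by these objects.

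Call a closed connected exact Lagrangian $M\subset X$ a \emph{polarized retract} if we are given a retraction $\rho\colon X\to M$ and a stable polarization $V=\rho^*TM$ extending the tautological one along $M$. This structure exists whenever $M\to X$ is a homotopy equivalence, and also for a core sphere in a tree plumbing of cotangent bundles of spheres.

Call an odd prime $p$ \emph{exceptional} if it divides the class number of $\Q(\cos\frac{2\pi}p)$. The Kummer--Vandiver conjecture asserts that there is no such prime, and there is none below $2^{31}$ \cite{HHO}. Our main result is the following.

\begin{thmintro}\label{t:main}
Let $M$ be a polarized retract of a Weinstein manifold $X$, and let $L\subset X$ be a closed connected exact Lagrangian such that $\psi(L)\simeq\psi(M)$ for some brane structures. Then $g_L$ has finite order in $[L,U/O]$, and every prime dividing this order is exceptional.

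In particular $g_L$ vanishes on all homotopy groups. It is null-homotopic if $[L,U/O]$ has no $p$-torsion for $p>2^{31}$, and in all cases if the Kummer--Vandiver conjecture holds.
\end{thmintro}

Without a retraction, the Gauss maps of different branes can still be compared in $X$. The Gauss map of a brane lifts to $SU/SO$, whose rational cohomology is an exterior algebra on classes of degrees $5,9,13,\dots$. A brane also has a fundamental class with coefficients in the orientation system $\Q_V$ of $V$.

\begin{thmintro}\label{t:maslov}
There are exterior generators $m_{4k+1}$, $k\geq1$, of $H^*(SU/SO;\Q)$ with the following property. Let $X^{2n}$ be any stably polarized Weinstein manifold, and let $L_i$ be branes with $\sum a_i[\psi(L_i)]=0$ in $K_0\Fuk(X)$. Then
\[\sum a_i\,\big(g_{L_i}^*m_{4k+1}\cap[L_i]\big)=0\quad\text{in } H_{n-4k-1}(X;\Q_V).\]
If moreover $V$ is trivial, $n\geq3$ and the $L_i$ are homotopy spheres, then $\sum a_i[g_{L_i}]=0$ in $\pi_n(U/O)$.
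\end{thmintro}

Up to nonzero factors and decomposable classes, the $m_{4k+1}$ are the usual higher Maslov classes. Decomposable classes of degree $4k+1$ first occur in degree $65$.

In a cotangent bundle we can relax embeddedness instead. Let $\Lambda\subset J^1M$ be a closed Legendrian submanifold, regarded as the lift of an exact Lagrangian immersion. We call $\Lambda$ \emph{unobstructed} if it is the microsupport of a simple sheaf $F$ over $\Z$ on $M\times\R$ which vanishes for $t\ll0$. We write $F_+$ for the restriction of $F$ to $M\times\{t\}$, $t\gg0$.

\begin{thmintro}\label{t:immersed}
Let $M$ be closed and connected, and let $\Lambda\subset J^1M$ be an unobstructed Legendrian such that $\Lambda\to M$ is a homotopy equivalence. Then $g_\Lambda$ vanishes on all homotopy groups. If the cohomology sheaves of $F_+$ are constant, all conclusions of Theorem~\ref{t:main} hold for $g_\Lambda$.
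\end{thmintro}

By Guillermou's quantization theorem \cite{Gu}, the lift of an embedded closed exact Lagrangian satisfies these hypotheses, with $F_+$ constant. The theorem of \cite{ACGK} is thus a special case.

\subsection{Characteristic cycles in algebraic $K$-theory}

Let $K$ be the algebraic $K$-theory spectrum of $\Z$ and $\bS$ the sphere spectrum. A \emph{$K$-orientation} of a stable spherical fibration $\omega$ of rank $0$ is a homotopy class of sections of $\omega\wedge K$ which generate each fibre as a $K$-module. By Atiyah duality, a $K$-orientation of $S^{TL-V}$ is a class in $\pi_0(L^{-V}\wedge K)$. In Section~\ref{s:cycle} we prove that branes have fundamental classes of this kind.

\begin{thmintro}\label{t:cycle}
Let $X$ be a stably polarized Weinstein manifold. There are $K$-orientations $\epsilon(L)$ of $S^{TL-V}$, one for each brane $L$, and a homomorphism
\[\cc\colon K_0\Fuk(X)\to\pi_0(X^{-V}\wedge K)\]
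which takes $[\psi(L)]$ to the image of $\epsilon(L)$.
\end{thmintro}

Pairs consisting of a spherical fibration and a $K$-orientation are classified by
\[Q=\fib(BGL_1\bS\to BGL_1K).\]
Let $\cG=SU/\mathrm{Spin}$ be the $2$-connected cover of $U/O$. The next result, proved in Section~\ref{s:universal}, says that $\epsilon(L)$ is a characteristic class of the Gauss map which almost determines it.

\begin{thmintro}\label{t:universal}
There is a map $\e\colon\cG\to Q$ with the following properties.
\begin{enumerate}
\item The Gauss map of a brane $L$ lifts to $\cG$, and for any lift $\tilde g$ the map $\e\circ\tilde g$ classifies $(S^{TL-V},\epsilon(L))$.
\item If the prime $p$ is not exceptional, the $p$-completion $\cG\to\cG^\wedge_p$ factors through $\e$ up to homotopy.
\end{enumerate}
\end{thmintro}

The first three theorems are deduced from these two in Section~\ref{s:gauss}.

The idea of lifting Kashiwara's characteristic cycle to the $K$-theory spectrum is due to Beilinson \cite{Be}, who treated constructible sheaves. It is close to the index theorem of Dwyer, Weiss and Williams \cite{DWW} and to the computations of continuous $K$-theory in \cite{Ef,Zh}. Theorem~\ref{t:universal}(2) takes the place that B\"okstedt's theorem on the rigid tube map \cite{Bo} has in \cite{ACGK}. Its proof at $2$ uses B\"okstedt's model for $K$ and is in the spirit of \cite{Ro}. At odd primes it is modelled on Igusa's framing principle \cite{Ig} and on Soul\'e's cyclotomic elements \cite{So}. Porcelli and Smith \cite{PS} have studied, by Floer homotopy theory, the related question of which bordism classes are determined by an object of a Fukaya category.

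\begin{rem}
We prove nothing about torsion at exceptional primes, should they exist. Our statements concern the objects $\psi(L)$ of \cite{NS}, and no comparison with holomorphic curves is used. The hypothesis $\psi(L)\simeq\psi(M)$ in Theorem~\ref{t:main} cannot be omitted: take the boundary connected sum of two copies of $T^*S^5$, and twist the polarization on the second by a generator of $\pi_5U$.
\end{rem}

\section{The characteristic cycle of a microsheaf}\label{s:cycle}

In this section the coefficient ring $R$ is $\Z$ or a finite field, and $K=K(R)$. We use non-connective $K$-theory, which commutes with filtered colimits and takes Verdier quotients to cofibre sequences \cite{BGT}. Sheaves are objects of derived $\infty$-categories, and we use the results of \cite{KS} with the conventions of \cite{NS}. For the six operations on sheaves of spectra see \cite{Vo}. Our spaces are locally compact, metrizable and finite-dimensional, so equivalences of sheaves are detected on stalks.

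\subsection{Tame sets and finite sheaves}

For a manifold $N$ we identify $J^1N$ with the part $\{\tau>0\}$ of the cosphere bundle of $N\times\R$. We use the projections
\[\fr\colon J^1N\to N\times\R,\qquad q\colon N\times\R\to N,\qquad \pi=q\circ\fr.\]
We write $\ms(F)$ for the microsupport of $F$ in the cosphere bundle, and call its projection the \emph{front} of $F$. Microsheaves are sections of the Kashiwara--Schapira stack.

Recall from \cite[Part 10]{Gu} that a Legendrian submanifold carries a simple microsheaf over $\Z$ exactly when its Maslov class and relative second Stiefel--Whitney class vanish, that is, when its Gauss map lifts to $\cG$. On a connected Legendrian, two simple microsheaves differ by a shift and a local system of rank one.

\begin{dfn}
A locally closed set $Z\subset J^1N$ is \emph{tame} if it lies in a countable union of Legendrian submanifolds and $\fr|_Z$ has discrete fibres. For $W\subset N\times\R$ open, $\cC_Z(W)$ is the category of sheaves $F$ on $W$ with $\ms(F)\subset Z$ whose stalks outside the front of $F$ are perfect. We call such sheaves \emph{finite}. A microsheaf on $Z$ is \emph{finite} if it is locally the image of a finite sheaf. Finite microsheaves form a sheaf of categories $\cM_Z$ on $Z$.
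\end{dfn}

By Sard's theorem, applied to local generating functions, $\fr(Z)$ meets each line $\{x\}\times\R$ in a null set. So fronts are closed and nowhere dense, and finiteness can be checked on a dense set of points. In particular $\cC_Z(W)$ is stable.

\begin{lem}\label{l:generic}
Let $Y_b\subset J^1N$, $b\in B$, be a smooth family of submanifolds of dimension at most $\dim N$, or a finite union of such families. After a generic small contact isotopy, each $\fr|_{Y_b}$ has finite fibres. If this already holds over a closed set $B_0\subset B$, we may use isotopies depending on $b$ and trivial over $B_0$.
\end{lem}
\begin{proof}
Let $m=\dim N$. The $k$-tuples of distinct points lying on a common $Y_b$ form manifolds of dimension at most $\dim B+km$. Having the same image under $\fr$ is a condition of codimension $(k-1)(m+1)$. Contact Hamiltonians move distinct points independently, so parametric transversality applies. It excludes such tuples when $k>\dim B+m+1$.
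\end{proof}

A \emph{box} is an open set $U\times(a,b)\subset N\times\R$ with $U$ a ball. The following variant of standard cut-off results (compare \cite{Gu,NS}) is proved in Appendix~\ref{a:local}.

\begin{lem}\label{l:local}
Let $Z$ be tame.
\begin{enumerate}
\item Let $\cF$ be a microsheaf supported in $Z$, and $z$ a point of its support. On a box around $\fr(z)$ there is a sheaf $F$, vanishing near the bottom of the box, such that $\ms(F)$ is a neighbourhood of $z$ in the support of $\cF$ and $F$ represents $\cF$ there.
\item A sheaf on a box which vanishes near the bottom, and is simple along a tame Legendrian submanifold, is finite. Hence simple microsheaves on tame Legendrians are finite.
\item For $y\in N\times\R$, microlocalization induces an equivalence of stalks
\[\cC_{Z,y}/\cC_{\emptyset,y}\simeq\bigoplus_{z\in Z,\ \fr(z)=y}\cM_{Z,z}.\]
\end{enumerate}
\end{lem}

\subsection{Construction of the cycle}

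Let $\cA_Z$ and $\cK_Z$ be the sheafifications of $K(\cC_Z(-))$ and $K(\cM_Z(-))$. Since $\cC_{\emptyset,y}$ is the category of perfect complexes, $\cA_\emptyset$ is the constant sheaf $K_{N\times\R}$. The microsupport of a sheaf on $W$ is proper over $W$, so microlocalization gives a sequence of $K$-modules
\begin{equation}\label{e:sequence}
K_{N\times\R}\to\cA_Z\to\fr_!\cK_Z.
\end{equation}
By Lemma~\ref{l:local}(3) it is a cofibre sequence. Its boundary map
\[\partial\colon\fr_!\cK_Z\to\Sigma K_{N\times\R}=q^!K_N\]
is adjoint to a map $\cK_Z\to\pi^!K_N$.

\begin{dfn}
The \emph{characteristic cycle} of $\cF\in\cM_Z(Z)$ is the image $\epsilon(\cF)$ of its class in
\[K(Z/N):=\pi_0\Gamma(Z;\pi^!K_N)=[\pi_!\bS_Z,K_N].\]
If $Z\to N$ is proper, its \emph{index} is the push-forward $\ind\cF=\pi_*\epsilon(\cF)\in K^0(N)$.
\end{dfn}

The groups $K(Z/N)$ admit restriction to open subsets, proper push-forward, and base change in $N$. For $N=\R^m$ we get Borel--Moore homology in degree $m$. For a Legendrian submanifold $Z$ we have $\pi^!K_N=\omega_Z\wedge K$ with $\omega_Z=S^{TZ-\pi^*TN}$, and transverse base change is the ordinary pull-back of sections.

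\begin{prop}\label{p:properties}
The characteristic cycle has the following properties.
\begin{enumerate}
\item It is additive, and it commutes with open restriction, with closed inclusions of tame sets and with reduction of coefficients from $\Z$ to $\F_\ell$. For a local system $\cL$ of free modules of finite rank, $\epsilon(\cF\otimes\cL)=\epsilon(\cF)\cdot[\cL]$.
\item Let $h\colon N'\to N$ be smooth, and assume that $N'\times_NZ\to J^1N'$ is a homeomorphism onto a tame set $Z'$. Then there is a pull-back $h^*\cF\in\cM_{Z'}(Z')$, and $\epsilon(h^*\cF)=h^*\epsilon(\cF)$.
\item If $Z\to N$ is proper and $\cF$ is the image of $F\in\cC_Z(N\times\R)$, then $\ind\cF=[F_+]-[F_-]$, where $F_\pm$ are the restrictions of $F$ far above and below the front.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The sequence \eqref{e:sequence} is $K$-linear, and is natural for inclusions of tame sets and for change of rings.

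(2) Since $\tau>0$ on $Z$, the map $h\times\mathrm{id}$ is non-characteristic. By \cite[Prop.~5.4.13]{KS}, pull-back takes $\cC_Z$ to $\cC_{Z'}$, and the microsupport of a pull-back lies over the original microsupport. Lemma~\ref{l:local}(3) identifies $\cM_Z$ with the sheafification of
\[\Omega\mapsto\colim_{W\supset\fr(\Omega)}\cC_Z(W)/\{F:\ms(F)\cap\Omega=\emptyset\}.\]
So pull-back descends to $\cM_Z$, and gives a map from the inverse image of \eqref{e:sequence} to the same sequence for $Z'$. Comparing the boundary maps gives the formula.

(3) The class of $\cF$ lifts to the global section $[F]$ of $\cA_Z$. Outside the front, this is a section of $K_{N\times\R}$. Its coboundary, in cohomology with supports in the front, is $\partial[\cF]$ up to a universal sign, which we fix by the identification $\Sigma K=q^!K$. Integration along $\R$ takes this coboundary to $[F_+]-[F_-]$.
\end{proof}

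In (2), if $Z$ is a Legendrian transverse to $h$ and $\cF$ is simple, then so is $h^*\cF$ \cite[Cor.~7.5.13]{KS}.

\begin{rem}\label{r:index}
If $Z\to N$ is proper, Lemma~\ref{l:local}(3) presents $\cF$ as a global section of the sheafified quotient $\cC_Z/\cC_\emptyset$, and $\ind\cF$ is obtained from this section by applying $\partial$. So the index commutes with pull-back whenever $Z'$ is tame, even if $N'\times_NZ\to Z'$ is not injective.
\end{rem}

\begin{cor}\label{c:orientation}
Let $R=\Z$, and let $\cF$ be simple on a connected tame Legendrian $\Lambda$. Then $\epsilon(\cF)$ is a $K$-orientation of $\omega_\Lambda$. The isomorphism class of the pair $(\omega_\Lambda,\epsilon(\cF))$ does not depend on $\cF$.
\end{cor}
\begin{proof}
Where $\Lambda$ is the $1$-jet of a function $f$, the microsheaf $\cF$ is represented by a shifted rank one local system $\cL$ on $\{t\geq f\}$. There $\epsilon(\cF)=\pm[\cL]$, by Proposition~\ref{p:properties}(3). Such points exist: otherwise the constant rank theorem would give a curve in a fibre of $\pi|_\Lambda$, along which $t$ is constant, contradicting tameness. So $\epsilon(\cF)$ generates one fibre, hence all.

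Changing $\cF$ multiplies $\epsilon(\cF)$ by $\pm[\cL]$ for a rank one local system $\cL$. The permutation module of the associated double cover is an extension of $\cL$ by $\Z$. Hence $[\cL]$ is the image of a stable cohomotopy class of degree one, and such a class is an automorphism of $\omega_\Lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:cycle}}\label{s:specialization}

We first recall the construction of \cite{NS}. We regard $X$ as a Weinstein domain with Morse--Smale Liouville field. Its skeleton $\mathfrak c\subset X\times\{0\}$ is a finite union of isotropic submanifolds.

Choose a vector bundle $V'$ with $V\oplus V'\simeq\R^m$, for $m$ large. The polarization gives a contact embedding of $X\times[-c,c]$ in $J^1\R^m$ with normal bundle $V'\otimes\C$. For $A\subset X\times[-c,c]$, let $\widehat A\subset J^1\R^m$ be a small open disc bundle of $V'|_A$. Then $\Sh(X)$ is the category of microsheaves supported on $\widehat{\mathfrak c}$. By Lemma~\ref{l:generic} we may assume that $\widehat{\mathfrak c}$ is tame.

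Put $Y=\widehat{X\times[-c,c]}$. Its one-point compactification is the Thom space of $V'$, so that
\[K(Y/\R^m)=\pi_0(X^{-V}\wedge K).\]
For a finite microsheaf on $\widehat{\mathfrak c}$, let $\cc$ be the push-forward of its characteristic cycle to this group. This is additive. We must show that $\psi(L)$ is finite, and compute its cycle.

Let $\Lambda_s$, for small $s>0$, be the image of a Legendrian lift of $L$ under the contact lift of the Liouville flow which multiplies $t$ by $s^2$. These Legendrians approach $\mathfrak c$ as $s\to0$, and the Gauss map of $\widehat\Lambda_s\simeq L$ is $g_L$. The family $\widehat\Lambda_s$ traces a Legendrian $Z_+\subset J^1(\R^m\times\R_{>0})$. On $Z_+$ the coordinate $\sigma$ dual to $s$ is the contact Hamiltonian of the family, and so is $O(s)$.

A brane structure is a simple microsheaf on $Z_+$. By doubling, Nadler and Shende represent it by a sheaf $F$ over $\{s>0\}$. The microsupport of $F$ agrees with $Z_+$ in $\Omega\times T^*\R_{>0}$, for a fixed neighbourhood $\Omega$ of $\widehat{\mathfrak c}$. The object $\psi(L)$ is the microlocalization on $\Omega$ of the nearby cycles $F_0=(j_*F)|_{s=0}$, where $j$ is the inclusion of $\{s>0\}$.

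\smallskip\noindent\emph{Step 1: extension across $s=0$.}
Let $\overline F$ be the pull-back of $j_*F$ by $s\mapsto\max(s,0)$. There are cofibre sequences
\[j_!F\to\overline F\to F_0\boxtimes\Z_{(-\infty,0]},\qquad F_0\boxtimes\Z_{(-\infty,0)}\to\overline F\to j_*F.\]
Apply the estimates for $j_!$ and $j_*$ in \cite[Thm.~6.3.1]{KS}, using that $\sigma\to0$ along $Z_+$. Over $\Omega\times\{s=0\}$, the first sequence places $\ms(\overline F)$ in $\widehat{\mathfrak c}\times\{\sigma\leq0\}$, and the second places it in $\widehat{\mathfrak c}\times\{\sigma\geq0\}$. So $\overline F$ defines a microsheaf $\overline\cF$ supported in
\[Z=Z_+\cup\big(\widehat{\mathfrak c}\times\{s\leq0,\ \sigma=0\}\big).\]
Forgetting $\sigma$ embeds $Z$ as a closed subset of $Y\times(-\infty,s_0)$, for some small $s_0>0$. We make $Z$ tame by contact isotopies depending on $s$ and trivial for $s\leq0$. We transport $\overline\cF$ along them \cite{GKS}, together with $Y\times(-\infty,s_0)$.

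\smallskip\noindent\emph{Step 2: finiteness.}
Near a point of $Z$ with $s=0$, represent $\overline\cF$ on a box as in Lemma~\ref{l:local}(1). The representative is finite over $s>0$ by Lemma~\ref{l:local}(2). A point outside $\fr(Z)$ with $s\leq0$ can be moved into $\{s>0\}$ by increasing $s$, without meeting the front. So the stalk there is perfect too. Over $s<0$ the microsheaf $\overline\cF$ is pulled back from $\psi(L)$. It follows that $\overline\cF$ and $\psi(L)$ are finite.

\smallskip\noindent\emph{Step 3: comparison of the slices.}
The slice of $\overline\cF$ at a small $s>0$ is simple. Let
\[\epsilon(L)\in K(\widehat\Lambda_s/\R^m)=\pi_0(L^{-V}\wedge K)\]
be its cycle, which is a $K$-orientation by Corollary~\ref{c:orientation}. Push $\epsilon(\overline\cF)$ forward to the Borel--Moore homology of $Y\times(-\infty,s_0)$. The restrictions of this class to the slices $Y\times\{s\}$ are all equal. By Proposition~\ref{p:properties}(2) they equal the image of $\epsilon(L)$ for $s>0$, and $\cc(\psi(L))$ for $s<0$. \qed

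\section{The universal orientation}\label{s:universal}

From now on $K=K(\Z)$.

\subsection{Families of Legendrian germs}

\begin{prop}\label{p:universal}
There is a map $\e\colon\cG\to Q$ with the following property. Let $\cF$ be simple on a tame Legendrian $\Lambda\subset J^1N$, let $z\colon B\to\Lambda$ be a map from a finite complex, and let $\tilde g\colon B\to\cG$ be any lift of $g_\Lambda\circ z$. Then $\e\circ\tilde g$ classifies $z^*(\omega_\Lambda,\epsilon(\cF))$.
\end{prop}
\begin{proof}
We may take $B$ to be a compact manifold with boundary, and all maps to be smooth. Consider a smooth family $(\Lambda_b,z_b)$, $b\in B$, of pointed Legendrian germs in $J^1\R^m$. Its tangent planes give a map $T\colon B\to U(m)/O(m)$. Its total space lifts to a Legendrian germ along $B$ in $J^1(B\times\R^m)$, with stable Gauss map $T$. Suppose that this germ is tame and that $T$ stably lifts to $\cG$. Then the germ carries a simple microsheaf, and Corollary~\ref{c:orientation} gives an element of $[B,Q]$.

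A germ with given base point and tangent plane is the $1$-jet, over that plane, of a function vanishing to third order. This is a convex condition. So every $T$ comes from a family, and two families with homotopic maps $T$ are joined by a family over $B\times[0,1]$. By Lemma~\ref{l:generic} these families can be made tame, relative to the ends in the second case.

Proposition~\ref{p:properties}(2) now shows that the element of $[B,Q]$ depends only on the homotopy class of $T$. It also shows that this element is natural in $B$, and is unchanged under pull-back by $\R^{m+1}\to\R^m$. Applied to thickened finite skeleta of $\cG$, the construction gives compatible homotopy classes. Let $\e$ be a map restricting to them.

Given $\Lambda$ and $z$, choose a surjection of vector bundles $B\times\R^m\to(\pi z)^*TN$. Composing with the exponential map gives a map $h$ from a neighbourhood of $B\times\{0\}$ to $N$, which is a submersion on each fibre. The pull-back of $\Lambda$ by $h$ is a tame family of germs, whose map $T$ represents $g_\Lambda\circ z$. Another application of Proposition~\ref{p:properties}(2) finishes the proof.
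\end{proof}

\subsection{The prime $2$}

\begin{prop}\label{p:two}
The $2$-completion of $\cG$ factors through $\e$.
\end{prop}
\begin{proof}
The composite $\cG\to Q\to BSL_1\bS$ classifies the spherical fibration of the tautological bundle $\cG\to B\mathrm{Spin}$. This holds on finite skeleta by construction, and so globally, since $BSL_1\bS$ has finite homotopy groups. Passing to fibres gives a map
\[e\colon SU\to SL_1K\]
over $\e$, whose restriction to $\mathrm{Spin}$ is the $J$-homomorphism followed by the unit of $K$.

Let $\bS'$ and $K'$ be the $K(1)$-localizations of $\bS$ and $K$ at $2$, and complete $KO$ and $KU$ at $2$. By \cite{Bo,RW}, the spectrum $K(\Z[\frac12])$ is $2$-adically the pull-back of $ko\to ku\leftarrow K(\F_3)$. With $c$ denoting complexification, we therefore have
\[\bS'=\fib(\psi^3-1\colon KO\to KO),\qquad K'=\fib(c(\psi^3-1)\colon KO\to KU).\]
The evident map $\bS'\to K'$ takes $1$ to a generator of $\pi_0K'=\Z_2$. So it is the unit, up to an invertible scalar. Its fibre is $\Sigma^{-1}\fib(c)\simeq KO$.

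Let $Q'$ be the $2$-connected cover of $\fib(BGL_1\bS'\to BGL_1K')$. Then $\Omega Q'\simeq BSO^\wedge_2$. The space $Q$ is $2$-connected, because $\pi_i\bS\to\pi_iK$ is bijective for $i\leq2$, and so $Q$ maps to $Q'$. It suffices to show that $\pi_i\cG\otimes\Z_2\to\pi_iQ'$ is bijective. For $i\geq3$ both groups are $\Z_2,\Z/2,\Z/2,\Z_2$ when $i\equiv1,2,3,5\pmod 8$ respectively, and both vanish otherwise.

Let $x_i$ generate $\pi_iSU$ for odd $i$, and let $n\equiv3\pmod8$. The map $\pi_n\bS'\to\pi_nK'$ is an injection $\Z/8\to\Z/16$, whose source is generated by the image of $J$. A generator of $\pi_n\mathrm{Spin}$ maps to $\pm2x_n$. Hence $2e(x_n)$ has order $8$, and $e(x_n)$ generates $\pi_nK'$. Its image in $\pi_nQ'$ is nonzero, which settles degree $n$.

For $n\geq11$, composition with $\eta$ gives surjections $\pi_{n-2}\to\pi_{n-1}\to\pi_n$ for both spaces. This settles degrees $n-1$ and $n-2$.

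It remains to treat degree $n+2$. Let $\delta\colon\Sigma^{-1}KU\to K'$ be the boundary map. The group $\pi_nK'$ is generated by $\delta(x_n)$, and $\pi_{n+2}K'\cong\pi_{n+2}Q'$ is generated by $\delta(x_{n+2})$. Put $P=S^n\cup_\eta e^{n+2}$. Extend $x_n$ to $v\colon P\to SU$, and choose $w\colon S^{n+2}\to P$ of degree $2$ on the top cell. The complex $P$ is a suspension of $\C P^2$, and the Chern character of $v$ has the form $y+(\frac12+b)y^2$ with $b\in\Z$. So $v\circ w$ is an odd multiple of $x_{n+2}$.

For some odd integer $a$, the classes $e\circ v$ and $a\,\delta\circ v$ in the reduced $K'$-cohomology of $P$ agree on $S^n$. Their difference comes from the top cell, so its composite with $w$ is divisible by $2$. Hence $e(x_{n+2})$ generates $\pi_{n+2}K'$.
\end{proof}

\subsection{A Legendrian whose index is a cyclotomic unit}

Let $p$ be an odd prime. Let $G\subset\C^\times$ be the cyclic group generated by $\gamma=e^{2\pi i/p}$, and let $B=S^{2d+1}/G$. Let $\beta\in\widetilde{KO}(B)$ be the class of the plane bundle associated with $\C$, minus $2$. We write $D\subset\C$ for a small open disc around $0$, and put
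\[N=(S^{2d+1}\times S^1\times D)/G\simeq B\times S^1.\]
Thus $K^0(N)=K^0(B)\oplus K^{-1}(B)$.

\begin{prop}\label{p:model}
There is a tame Legendrian $\Lambda\subset J^1N$, proper over $N$, with a simple microsheaf $\cF$, such that the following holds. Both are compatible with increasing $d$.
\begin{enumerate}
\item Over some arc of $S^1$, one sheet of $\Lambda$ is the $1$-jet of a function. The Gauss map of $\Lambda$ is the collapse $\Lambda\to\Sigma B$ onto this sheet, followed by the adjoint of $\pm\beta\colon B\to\Z\times BO\simeq\Omega(U/O)$.
\item Let $\kappa\in K^{-1}(B)$ be the component of $\ind\cF$. For a prime $\ell\equiv1\pmod p$, the image of $\kappa$ in $K(\F_\ell)^{-1}(B)$ is $\sum_\chi[\chi]\cdot u_\chi$. Here $\chi$ runs over the characters $G\to\F_\ell^\times$, the $u_\chi$ lie in $K_1(\F_\ell)=\F_\ell^\times$, and
\[u_\chi=\pm\chi(\gamma)^j\big(1-\chi(\gamma)\big)^{\pm1}\quad\text{for }\chi\neq1,\]
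with $j$ and the signs independent of $\chi$ and $\ell$.
\end{enumerate}
\end{prop}
\begin{proof}
We construct a $G$-invariant Legendrian over $S^1\times D$ with an equivariant microsheaf, and then pass to the quotient $N$. Over an arc $I=[-1,1]\subset S^1$ we use the generating function
\[f(s,x,v)=\operatorname{Re}(v^p)+s|v|^2-\operatorname{Re}(\bar xv),\qquad v\in\C.\]
For fixed $(s,x)$ the critical set is a compact real algebraic set on which a nonconstant harmonic function vanishes. It contains no closed curve, so it is finite. For $x=0$ and $s=1$ it consists of a minimum at the origin and a free orbit of saddles. For $s=-1$ it consists of a maximum at the origin and a free orbit of saddles.

Let $F$ be the proper direct image of $\Z_{\{t\geq f\}}$ along $v$. At infinity $\partial_vf$ is at least comparable to the other derivatives of $f$, so $F$ is simple along the Legendrian generated by $f$. Its stalks are $\Gamma_c(\{f\leq t\};\Z)$, and they vanish for $t\ll0$.

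Over the complementary arc, join the two orbits of saddle sheets equivariantly by $1$-jets of functions whose $x$-derivative at $x=0$ is nonzero. Join the two central sheets by the product of $D$ with a zigzag, up to adding an invariant function. The two cusps of the zigzag are chosen to make up for the difference $2$ between the Morse indices. For small $D$ the result is embedded and tame. The microstalks to be joined have equal degrees, so the microsheaf of $F$ extends equivariantly. On the saddles the gluing is multiplication by some $\pm\gamma^i$ in $\Z[G]$.

(1) Over $I$ the generating function gives a null-homotopy of the Gauss map, by deforming the Hessian linearly to the identity. A sheet which is a $1$-jet has another null-homotopy, since it is transverse to the vertical. Under Bott periodicity the two differ by the negative eigenbundle of the Hessian; see \cite[\S2.2]{ACGK}. These bundles are $0$ at the minimum, $\beta+2$ at the maximum, and trivial lines at the saddles. In the Mayer--Vietoris sequence the two contributions of the saddles cancel. The zigzag contributes a trivial bundle, which cancels the rank $2$. What remains is $\pm\beta$, on the sheet of maxima.

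(2) By Remark~\ref{r:index} we may restrict to $x=0$. There $G$ acts trivially on the base $S^1\times\R$. After reduction modulo $\ell$, the restricted object therefore splits as $\bigoplus_\chi\chi\boxtimes\cF_\chi$, where $\cF_\chi$ is a finite microsheaf over $S^1$. This gives the stated form of $\kappa$, with $u_\chi$ the second component of
\[\ind\cF_\chi\in K(\F_\ell)^0(S^1)=\Z\oplus\F_\ell^\times.\]

Let $\chi\neq1$. The central sheet does not contribute to $\cF_\chi$, since $G$ acts trivially on its microstalks. So $\cF_\chi$ is represented by a sheaf on $S^1\times\R$. This sheaf vanishes below the value of the saddles, and above it is a local system of rank one in degree $1$. By Proposition~\ref{p:properties}(3), $u_\chi^{\pm1}$ is the monodromy of this local system.

To compute the monodromy, use the identification
\[H^1_c(\{f\leq t\})=\ker\big(\Z^{\pi_0\{f>t\}}\to\Z\big).\]
For $t\gg0$ this is the augmentation ideal of $\Z[G]$. The class of a saddle is the difference of the two components reached by its ascending separatrices. For $s=1$ these are adjacent unbounded components. So the microstalk $\Z[G]$ of the saddles maps to the augmentation ideal by multiplication by $1-\gamma$, up to $\pm G$. For $s=-1$ each saddle joins one unbounded component to the bounded one. So the restriction from the augmentation ideal to the microstalk is the inclusion, up to $\pm G$. The monodromy is therefore $1-\chi(\gamma)$, up to a sign and a power of $\chi(\gamma)$.
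\end{proof}

\subsection{Proof of Theorem~\ref{t:universal}}

Part (1) is Proposition~\ref{p:universal}, applied to the Legendrian $\widehat\Lambda_s$ of Subsection~\ref{s:specialization}. For $p=2$, part (2) is Proposition~\ref{p:two}. Let now $p$ be odd and not exceptional, and let $G$ be as above. We need an elementary lemma.

\begin{lem}\label{l:operation}
Let $\phi\colon BSO\to BSO^\wedge_p$ be an $H$-map which is injective on $\widetilde{KO}(BG)/p$. Then $\phi$ is a $p$-adic equivalence.
\end{lem}
\begin{proof}
Composing with realification and complexification gives an additive operation $\Phi$ on reduced complex $K$-theory. Write $\Phi(H-1)=f(H)\in\Z_p[[H-1]]$ for the universal line bundle $H$. Evaluating on $\prod(H_i-1)$ over $(S^2)^j$ shows that $\Phi$ acts on $\pi_{2j}$ as multiplication by $\big((H\frac d{dH})^jf\big)(1)$.

Write $f\equiv\sum_{a\in\F_p^\times}c_a(H^a-1)$ modulo $(p,H^p-1)$. The operator $H\frac d{dH}$ preserves this ideal, so for $j>0$ the multiplier is $\sum c_aa^j$ modulo $p$. This is also the eigenvalue of $\Phi$ on the vector $\sum_bb^{-j}(H^b-1)$ of $\widetilde{KU}(BG)/p$. For even $j$ that vector lies in $\widetilde{KO}(BG)/p$, where $\Phi=2\phi$ is injective. So the multiplier is a unit for all even $j>0$.
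\end{proof}

We use the theorem of Dwyer and Mitchell \cite{DM}, combined with the now proved Quillen--Lichtenbaum conjecture as in \cite[\S2]{BM}. It states that for non-exceptional odd $p$,
\begin{equation}\label{e:splitting}
K^\wedge_p\simeq\Sigma^5ko^\wedge_p\vee C,
\end{equation}
where $\pi_iC=0$ unless $i=0$ or $i\equiv2,3\pmod4$.

Let $\lambda$ be the projection to the first summand, and $\nu\colon K\to ko$ the ring map induced by $\Z\subset\R$. If $\theta$ is a $K$-orientation of $\omega$, then $\nu(\theta)$ is a $ko$-orientation. So $\lambda(\theta)/\nu(\theta)$ is an untwisted class, and this defines a map
\[r\colon Q\to\Omega^\infty\Sigma^5ko^\wedge_p.\]
It suffices to show that $r\circ\e$ is a $p$-adic equivalence. We shall apply Lemma~\ref{l:operation} to $\phi=\Omega(r\circ\e)\colon BSO\to BSO^\wedge_p$.

Take $\Lambda$ and $\cF$ from Proposition~\ref{p:model}. By Proposition~\ref{p:universal},
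\[\lambda(\epsilon(\cF))=(r\circ\e\circ\tilde g)\cdot\nu(\epsilon(\cF)).\]
By Proposition~\ref{p:model}(1), the first factor is the suspension of $\pm\phi(\beta)$, extended by zero from one sheet. On that sheet $\pi$ is an open embedding and $\epsilon(\cF)=\pm1$. Pushing forward to $N$ gives $\lambda(\kappa)=\pm\phi(\beta)$. We complete at $p$ and let $d\to\infty$, so that $\kappa\in(K^\wedge_p)^{-1}(BG)$.

For $a\in\F_p^\times$, write $[a]$ for pull-back along the corresponding automorphism of $G$. The involution $[-1]$ acts trivially on $\widetilde{KO}(BG)$. It acts by $-1$ on $H^s(BG;A)$ for $s\equiv1,2\pmod4$ and any coefficients $A$. By the Atiyah--Hirzebruch spectral sequence, $C^{-1}(BG)$ has no nonzero invariants. So \eqref{e:splitting} shows that $\lambda$ identifies the invariants of $[-1]$ in $(K^\wedge_p)^{-1}(BG)$ with $\widetilde{KO}(BG)$.

The classes $[a]\beta$, for $a\in\F_p^\times/\{\pm1\}$, form a $\Z_p$-basis of $\widetilde{KO}(BG)$. Suppose that $\phi(\sum n_a[a]\beta)$ is divisible by $p$, where $n_a\in\Z$. By the last two paragraphs,
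\begin{equation}\label{e:divisible}
\sum n_a\big([a]\kappa+[-a]\kappa\big)\ \text{ is divisible by }p.
\end{equation}

Let $\ell\equiv1\pmod p$ be prime, and let $R(G)$ be the representation ring of $G$ over $\F_\ell$. The product map
\[R(G)\otimes\F_\ell^\times\otimes\Z_p\to(K(\F_\ell)^\wedge_p)^{-1}(BG)\]
is bijective. Indeed $KU^{-1}(BG)=0$, and $\psi^\ell$ acts trivially on $R(G)$. So Quillen's fibre sequence \cite{Qu} identifies the target, as an $R(G)$-module, with the cokernel of $\ell-1$ on $R(G)\otimes\Z_p$.

Put $\eta_a=(1-\gamma^{a})(1-\gamma^{-a})$. Reading off the coefficients of the nontrivial characters in \eqref{e:divisible}, Proposition~\ref{p:model}(2) shows that $\prod\eta_{1/a}^{\,n_a}$ is a $p$-th power modulo every prime of $\Z[\gamma]$ above $\ell$. This holds for all $\ell\equiv1\pmod p$. By Chebotarev's theorem the product is a $p$-th power in $\Q(\gamma)$, and hence in its real subfield.

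Now $\eta_1$ generates the prime above $p$ in the real subfield. The quotients $\eta_a/\eta_1$ are the squares of the standard basis of the real cyclotomic units. The index of those units among all units is the class number \cite[Thm.~8.2]{Wa}, which is prime to $p$. So the $\eta_a$ are independent modulo $p$-th powers, and $p$ divides every $n_a$. Thus $\phi$ is injective on $\widetilde{KO}(BG)/p$, and Lemma~\ref{l:operation} applies. \qed

\begin{cor}\label{c:detect}
Let $\tilde g\colon Y\to\cG$ be a map from a finite complex such that $\e\circ\tilde g$ is null-homotopic. Then $\tilde g$ has finite order, divisible only by exceptional primes. In particular $\e$ is injective on homotopy groups.
\end{cor}
\begin{proof}
The group $[Y,\cG]$ is finitely generated, and $\tilde g$ vanishes in $[Y,\cG^\wedge_p]=[Y,\cG]\otimes\Z_p$ for every non-exceptional $p$, including $p=2$. The homotopy groups of $\cG$ have no odd torsion.
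\end{proof}

\section{The stable Gauss map}\label{s:gauss}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $h=\rho|_L$. Since $V=\rho^*TM$, the retraction induces a map $X^{-V}\to M^{-TM}$. Theorem~\ref{t:cycle} then gives
\[h_*\epsilon(L)=\epsilon(M)\quad\text{in }\pi_0(M^{-TM}\wedge K)=K^0(M).\]
The Gauss map of $M$ is null-homotopic. So, by Theorem~\ref{t:universal}(1), $\epsilon(M)$ is the image of a unit $u\in\bS^0(M)$.

The rank map $K\to H\Z$ turns $\epsilon(L)$ into an orientation of $TL-V$. The associated Gysin map $h_!\colon H^*(L;\Z)\to H^*(M;\Z)$ takes $1$ to $\pm1$. Hence $h_!h^*=\pm\mathrm{id}$, and $h_!$ is surjective. The two cohomology groups are finitely generated, and they are isomorphic because they are the endomorphisms of isomorphic objects. So $h_!$ is bijective.

By Poincar\'e duality, $h_!$ is the map induced on homology by $L^{-V}\to M^{-TM}$. This map of finite spectra is therefore an equivalence. Let $\theta\in\pi_0(L^{-V})$ be the class with $h_*\theta=u$. Then $\epsilon(L)$ is the image of $\theta$ under $\bS\to K$. As a section of $S^{TL-V}$, the class $\theta$ thus has degree $\pm1$ in each fibre, and it trivializes the pair $(S^{TL-V},\epsilon(L))$.

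By Theorem~\ref{t:universal}(1), $\e\circ\tilde g$ is null-homotopic for a lift $\tilde g$ of $g_L$. Corollary~\ref{c:detect} gives the assertion on the order, because $\cG\to U/O$ is an infinite loop map. In particular the order is odd. Since $\pi_*(U/O)$ has no odd torsion, $g_L$ vanishes on homotopy groups.
\end{proof}

The proof uses only that $\psi(L)$ and $\psi(M)$ have the same class in $K_0\Fuk(X)$, and that $H^*(L;\Z)$ and $H^*(M;\Z)$ are isomorphic groups.

\begin{proof}[Proof of Theorem~\ref{t:maslov}]
By Borel's theorem, $\pi_*K\otimes\Q$ has a basis consisting of $1$ and of classes $b_k$ of degree $4k+1$, $k\geq1$. Rationally, a $K$-orientation is its underlying ordinary orientation multiplied by $1+\sum y_kb_k$. This defines classes $y_k\in H^{4k+1}(Q;\Q)$, which give a rational equivalence $Q\to\prod K(\Q,4k+1)$.

Put $m_{4k+1}=\e^*y_k$, a class in $H^*(\cG;\Q)=H^*(SU/SO;\Q)$. Since $\e$ is injective on homotopy groups, $m_{4k+1}$ is nonzero on $\pi_{4k+1}\cG$. So these classes are exterior generators. By Theorem~\ref{t:universal}(1), the coefficient of $b_k$ in $\cc(\psi(L))$ is the image of $g_L^*m_{4k+1}\cap[L]$. The first assertion now follows from Theorem~\ref{t:cycle}.

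Suppose that $V$ is trivial and that $L$ is a homotopy sphere. Choose a stable framing of $L$ compatible with its orientation. Then $\epsilon(L)=1+y$ with $y\in\pi_nK$. The push-forward of $\epsilon(L)$ to a point is $y$ plus the image of the framed bordism class of $L$. The map $\pi_nK\to\pi_nQ$ kills the second term and takes $y$ to $\e_*[g_L]$. So $\e_*(\sum a_i[g_{L_i}])=0$, and we conclude by Corollary~\ref{c:detect}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:immersed}]
By Lemma~\ref{l:generic} and \cite{GKS} we may assume that $\Lambda$ is tame. Then $F$ is finite by Lemma~\ref{l:local}(2), and its microsheaf $\cF$ satisfies $\pi_*\epsilon(\cF)=[F_+]$ by Proposition~\ref{p:properties}(3).

As $\pi$ is a homotopy equivalence, $\Lambda^{-\pi^*TM}\to M^{-TM}$ is an equivalence. Let $\theta$ be the section of $\omega_\Lambda$ with $\pi_*\theta=1$. The projection formula gives
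\[\epsilon(\cF)=\theta\cdot\pi^*[F_+].\]
So $\theta$ trivializes $\omega_\Lambda$. For a lift $\tilde g$ of $g_\Lambda$, the map $\e\circ\tilde g$ therefore classifies the trivial fibration with the orientation $\pi^*[F_+]$.

By additivity, $[F_+]=\sum(-1)^i[H^iF_+]$. If the local systems $H^iF_+$ are constant, this class is $\pm1$, and Corollary~\ref{c:detect} applies to $\tilde g$. In general they become constant on any sphere of dimension at least $2$ mapping to $\Lambda$. So $\e\circ\tilde g$ vanishes on homotopy groups, and by Corollary~\ref{c:detect} so does $\tilde g$.
\end{proof}

\appendix

\section{Sheaves modulo constant sheaves}\label{a:local}

We prove Lemma~\ref{l:local}, using two operations on sheaves.

\subsection{Normalization and cut-off}

Let $F$ have microsupport in a tame set. Call a box $W=U\times(a,b)$ \emph{good} for $F$ if the front of $F$ misses $U\times(a,a']$ for some $a'>a$. The front is closed and meets vertical lines in null sets. So every point has arbitrarily small neighbourhoods which are good boxes for any finite collection of such sheaves.

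Let $F_-$ be the constant value of $F$ near the bottom of a good box. Since $\tau\geq0$ on the microsupport, the microlocal Morse lemma gives $\Gamma_c(\{x\}\times[a',b);F)=0$ for all $x\in U$. Hence $q_!(F|_W)$ is constant with value $F_-[-1]$. Put
\[F^W=\fib\big(F|_W\to q^!q_!(F|_W)\big).\]
This sheaf differs from $F$ by the constant sheaf $F_-$. It vanishes near the bottom, and $\Gamma_c(W;F^W)=0$. The functor $F\mapsto F^W$ is exact, kills constant sheaves and preserves finiteness.

Next let $F$ be any sheaf near $y$, and let $z$ be an isolated point of the fibre of $\ms(F)$ over $y$. Apply the refined cut-off lemma \cite[Prop.~5.2.3]{KS} to a small convex cone around $z$. It gives a map $F_z\to F$ near $y$ which is a microlocal isomorphism near $z$, and such that $z$ is the only point of $\ms(F_z)$ over $y$. Over a small neighbourhood of $y$, the set $\ms(F_z)$ then lies in the region where $F_z\to F$ is a microlocal isomorphism.

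\subsection{Proof of Lemma~\ref{l:local}}

For (1), take any sheaf $F$ representing $\cF$ near $z$, and replace it by $F_z^W$.

Suppose now that $\ms(F)\subset Z$. The fibre of $\ms(F)$ over $y$ is compact and discrete, hence finite. The cone of $\bigoplus F_z\to F$ has no microsupport over $y$, so it is constant near $y$. On a small good box we obtain
\begin{equation}\label{e:split}
F^W\simeq\bigoplus_zF_z^W.
\end{equation}

For (2), let $x$ be a regular value of the projection of the Legendrian to $N$. The vertical line over $x$ meets the front in a discrete closed set. Near each of its points, \eqref{e:split} shows that $F$ differs by a constant sheaf from a finite sum of shifts of sheaves $R_{\{t\geq f\}}$. So the stalks on the two sides differ by a perfect complex. Starting from the bottom, all stalks on this line outside the front are perfect. Regular values are dense, which proves (2).

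For (3), note that if $F$ is finite, then so are the summands in \eqref{e:split}. This gives essential surjectivity. To prove full faithfulness, recall that morphisms in $\cM_{Z,z}$ are given by the stalk of $\mu hom$ \cite[Thm.~6.1.2]{KS}. Sato's triangle \cite[\S\S4.3--4.4 and Prop.~3.1.15]{KS} gives a cofibre sequence
\[T(F,F')\to\mathcal Hom(F,F')_y\to\bigoplus_z\mu hom(F,F')_z,\]
where
\[T(F,F')=\colim_{W\ni y}\Hom\big(\Gamma_c(W;F)[\dim W],\Gamma(W;F')\big).\]
Any class in $T(F,F')$ is defined on some good box $W$, and so maps to zero in $T(F^W,F')$. Therefore every microlocal morphism from $F$ to $F'$ is induced by a map $F^W\to F'$, for some $W$. Likewise, a map $F\to F'$ which is microlocally zero becomes zero on some $F^W$. The cone of $F^W\to F$ is a perfect constant sheaf, so these two facts say that the functor from the Verdier quotient is full and faithful. \qed

\end{document}
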